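\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{{\cal A}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{~\fbox{}\medskip}

\begin{document}

\title{\bf Critical Percolation on Planar Quasicrystals:\\ Box Crossings without $SLE_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct self-dual, linearly repetitive planar lattices on which homogeneous Bernoulli bond percolation is critical at $p=1/2$ and has the box-crossing property, but violates Cardy's formula in every system of coordinates. The lattices differ from $\ZZ^2$ on an arbitrarily small fraction of the edges. The dimension of the critical clusters can be any number in $(1,2)$, and at the same time the correlation length exponent can be any sufficiently large number. Both power laws hold up to constant factors. This gives a two-parameter continuum of universality classes.
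\end{abstract}

\noindent{\bf Keywords:} percolation, universality, critical exponents, quasicrystal, SLE.

\noindent{\bf AMS Subject Classification:} 60K35, 82B43, 82B27, 52C23.

\section{Synopsis}

Critical percolation is expected to have the same scaling limit on all reasonable planar lattices. We show that this is false if ``reasonable'' includes linearly repetitive lattices, a standard model of perfectly ordered quasicrystals. It remains false if self-duality and the Russo--Seymour--Welsh box-crossing property are assumed as well. In fact two critical exponents can be prescribed (Theorem~\ref{main}). For the dimension of the clusters we obtain every value that box-crossing allows.

The lattices are built from nested checkerboards. At each scale, a black square is very likely to carry an open circuit and a white square a dual circuit. A corner where four squares meet then acts as one bond of a coarser percolation model, and these bonds make up the checkerboard of the next scale. A reflection symmetry keeps certain bonds fair at every scale.

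The coarse description cannot be exact. Box-crossing requires it to fail with a probability that stays bounded below at all scales, so its errors are not summable. The main work is to obtain exact exponents in spite of this, above all away from $p=1/2$ (Lemmas~\ref{local}--\ref{window}). We prove estimates that are uniform over a family of constructions, and then choose the construction scale by scale.

\section{Introduction}

Schramm~\cite{schramm} identified $SLE_6$ as the only possible conformally invariant limit of the percolation exploration path. Smirnov~\cite{smirnov} proved Cardy's formula~\cite{cardy} for site percolation on the triangular lattice, and Camia and Newman~\cite{cn} gave a complete proof that the path converges. It follows that on that lattice critical clusters have dimension $91/48$~\cite{lsw} and the correlation length exponent is $4/3$~\cite{kesten,sw}.

The main question left by this work is how far these conclusions are independent of the lattice~\cite{lpsa,beffara}. There are positive results for isoradial graphs~\cite{gm,hm}; those of~\cite{gm} cover Penrose tilings with their canonical edge weights. Recent preprints prove Cardy's formula for Voronoi percolation~\cite{voronoi} and for bond percolation on $\ZZ^2$~\cite{square}. The Voronoi proof uses the symmetry between the two colours and needs no periodicity.

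In the other direction, Luck~\cite{luck}, extending the Harris criterion~\cite{harris}, argued that an aperiodic modulation with large enough fluctuations should change critical exponents. Weinrib and Halperin~\cite{wh} made a similar prediction for correlated disorder. Non-universal exponents are also familiar on hierarchical lattices~\cite{bo}, and hierarchical constructions have given counterexamples for percolation on unimodular graphs~\cite{ah}.

Our purpose is to realize this phenomenon rigorously, with exact exponents, in a model that has the usual qualitative features of a periodic one. The edges are independent and have the same parameter. The graph is planar and self-dual, has bounded degrees, and is roughly isometric to $\ZZ^2$. Every pattern of size $r$ occurs in every square of size $Cr$; this is linear repetitivity~\cite{lp}. Box-crossing holds uniformly in scale and position, so the exploration path has subsequential limits by~\cite{ab}. Thus these properties together cannot replace Smirnov's theorem as the input to~\cite{cn}, even up to a homeomorphism of the plane.

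We do not settle universality for periodic lattices, such as site percolation on $\ZZ^2$; our lattices are not periodic. Nor do we prove that their scaling limits are unique.

Three ideas are borrowed. Replacing a cell by one bond is real-space renormalization~\cite{rks}. Building reliable switches from unreliable ones goes back to Moore and Shannon~\cite{ms}. The proof of Lemma~\ref{window} follows the plan of Kesten's~\cite{kesten} proof that four-arm probabilities are stable near criticality, with Lemmas~\ref{local} and~\ref{growth} in place of translation invariance and separation of arms.

Section~\ref{defs} contains definitions, and Section~\ref{lapa} the construction. Section~\ref{box} treats $p=1/2$, and Section~\ref{piv} treats $p$ near $1/2$. The main theorem is stated and proved in Section~\ref{final}. An elementary lemma on sequences is left to the appendix.

\section{Preliminary Definitions}\label{defs}

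Distances are measured in the supremum norm $|\cdot|$. If $Q$ is a square, $aQ$ is the concentric square with $a$ times its side.

\subsection{Switches}

Colour the unit square $[i,i+1]\times[j,j+1]$ black if $i+j$ is even, and white otherwise. Each point of $\ZZ^2$ is a {\bf switch}, which is open or closed. We repaint the Euclidean disc of radius $1/10$ about a switch black if it is open, and white if it is closed. A {\bf black path} is a path in the interior of the resulting black set, and similarly for white.

With the black unit squares as vertices and the switches as edges, we obtain a rotated square lattice. Black paths represent open paths, and white paths represent dual paths. The word {\bf vertex} will always mean the centre of a black unit square.

Given an integer $J$ and {\bf letters} $\sigma:\ZZ^2\to\{-1,0,1\}$, we form a planar graph $G$. The edge at $x$ is kept if $\sigma(x)=0$. It is replaced by $J$ edges in parallel if $\sigma(x)=1$, and by $J$ edges in series if $\sigma(x)=-1$. Under Bernoulli bond percolation $\PP_p$ on $G$ the switches are independent, and are open with probabilities
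\begin{equation}\label{probs}
p,\qquad 1-(1-p)^J,\qquad p^J
\end{equation}
respectively. A switch with letter $0$ is called {\bf neutral}.

For squares $K\subset K'$, let $\cA(K,K')$ be the event that four disjoint paths of alternating colours cross the annulus between them. It is the sure event if $K=K'$.

We use one topological fact. In an open square, call a black component and a white component adjacent if they share a piece of boundary. Each interface curve disconnects the square, so \emph{the adjacency graph of the components is a tree}.

\subsection{A Crossing Event of the Square Lattice}

Let $m$ be even. Let $\Psi_m$ be the event that a black path in $[-m-\frac12,m+\frac12]^2$ joins the parts of its boundary lying in the first and third quadrants. It depends on the switches $z$ with $|z|\le m$. By duality, its complement is the event that a white path joins the parts in the second and fourth quadrants. (As $m$ is even, the boundary squares next to the axes have the colours of these four arcs.)

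Let $\psi_m(g)$ be the probability of $\Psi_m$ when the switches are open independently with probability $g$. By symmetry $\psi_m(1/2)=1/2$. By Russo's formula, $A(m)=\psi_m'(1/2)$ is the expected number of pivotal switches. Put
\begin{equation}\label{gamma}
\gamma=\liminf_{m\to\infty}\frac{\log A(m)}{\log m}.
\end{equation}
The only result on the square lattice that we need is that the expected number of pivotal edges at criticality grows at least like a power, that is, $\gamma>0$~\cite{kesten}.

We also use the Harris--FKG inequality and the Moore--Shannon inequality~\cite{ms},
\begin{equation}\label{msineq}
g(1-g)\psi_m'(g)\ge\psi_m(g)(1-\psi_m(g)).
\end{equation}

\section{Lattices and Paths}\label{lapa}

Fix $0<\mu'<\mu<1$ and a large odd integer $L$. Let $J$ and $J'$ be the largest even integers not exceeding $L^\mu$ and $L^{\mu'}$, and let $\varepsilon=L^{-30}$. How large $L$ must be depends only on $\mu,\mu'$ until Section~\ref{final}. In particular we assume $J\ge100$, $L\ge100J$ and $A(J),A(J')\ge10^5$.

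The construction depends on two sequences,
\[
m_k\in\{J',J\}\quad(k\ge0),\qquad \rho_0=0,\quad\rho_k\in\{-1,1\}\quad(k\ge1).
\]
Constants $c,C$, and those implied by $\asymp$, may depend on $L,\mu,\mu'$. They never depend on the level $k$, on $p$, or on these sequences.

\subsection{The Lattice}

A {\bf $k$-square} is a square $L^k([i,i+1]\times[j,j+1])$. We call it black if $i+j$ is even, and white otherwise. A {\bf $k$-switch} is a point of $L^k\ZZ^2$, and the square of side $L^k$ centred there is a {\bf $k$-cell}. Since $L$ is odd, a $(k+1)$-cell is a union of $L^2$ $k$-cells. We write $Q_k(x)$ for the $k$-cell containing $x\in\ZZ^2$.

The parity of a $k$-switch $c$ is $e(c)=(-1)^{c_1+c_2}$. It equals $1$ exactly when the black $k$-squares at $c$ lie to its north-east and south-west.

We give each $k$-switch a letter $\sigma_k$. A $k$-switch is uniquely of the form $c+L^kz$, with $c$ a $(k+1)$-switch and $|z|<L/2$. Set $\sigma_k(0)=0$ for all $k$, and
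\[
\sigma_k(c+L^kz)=f_k(\sigma_{k+1}(c),e(c),z),
\]
where the first applicable line is used in
\[
f_k(\tau,e,z)=\begin{cases}
\tau\,{\bf 1}\{z_2\ne-\tau ez_1\}&\text{if }\tau\ne0\text{ and }|z|\le J,\\
0&\text{if }\tau=0\text{ and }|z|\le m_k,\\
\operatorname{sgn}(ez_1z_2)&\text{if }\min(|z_1|,|z_2|)\le6J,\\
\rho_k\operatorname{sgn}(ez_1z_2)&\text{otherwise.}
\end{cases}
\]
Every point lies in $Q_k(0)$ for large $k$, so the recursion determines all letters. Our lattice $G$ is the one with letters $\sigma=\sigma_0$.

In words, a black $(k+1)$-square has a {\bf frame} of width $6JL^k$ in which the $k$-switches have letter $1$. In the frame of a white square they have letter $-1$, and on the sides of the squares they are neutral. Inside the frame the letters agree with it if $\rho_k=1$ and are opposite if $\rho_k=-1$. The letter of a corner $c$ only affects the {\bf zone} $|z|\le J$.

\begin{lemma}\label{sym}
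\begin{itemize}
\item[(a)] Reflection in the vertical axis maps $G$ to its dual. In the cell of a neutral $k$-switch, reflection in the vertical line through the centre exchanges the colours and negates the letters. Any two such cells are congruent, with their colours and letters.
\item[(b)] $G$ is linearly repetitive: the pattern of letters in any square of side $r\ge1$ occurs, translated by a vector of $2\ZZ^2$, in every square of side $Cr$.
\item[(c)] In each $1$-cell, at most a fraction $26J/L$ of the letters $\sigma_0$ are non-zero.
\end{itemize}
\end{lemma}

\pf With $\bar z=(-z_1,z_2)$ we have
\[
f_k(\tau,e,\bar z)=f_k(\tau,-e,z)=-f_k(-\tau,e,z).
\]
This gives (a) by induction on the level.

For (b), take the least $k\ge1$ with $r\le L^k/4$. The pattern is determined by its position modulo $2L^k\ZZ^2$ and the letter of at most one $k$-switch. Every $2\times2$ block of $(k+1)$-cells contains $k$-switches with each letter in each class modulo $2L^k\ZZ^2$: take them in the frames and on the sides.

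Part (c) holds because $\rho_0=0$.\epf

\subsection{Cores, Gates, Crossings and Collars}

Fix $p\in[1/2,3/5]$. Let $(\omega_s)_{1/2\le s\le p}$ be the monotone coupling of the measures $\PP_s$. On this interval the derivatives of the probabilities~(\ref{probs}) lie between a constant $c>0$ and $1$. A point is {\bf firmly black} if it is black in $\omega_{1/2}$, and {\bf firmly white} if it is white in $\omega_p$. When $p=1/2$ the word ``firmly'' can be ignored.

Let $k\ge1$. The {\bf depth} of a point of a $k$-square $S$ is its distance to $\partial S$ in units of $L^{k-1}$. The {\bf heart} of $S$ is the set of points of depth greater than $3J$. For a $k$-switch $c$, let $\Lambda_k(c)$ be the open square of side $10JL^{k-1}$ centred at $c$. Note that $\Lambda_k(c)\subset Q_k(c)$. We use four kinds of curves.
\begin{itemize}
\item A {\bf core} of $S$ is a closed curve, firmly of the colour of $S$, that lies at depths in $[2J,3J]$ and winds once around the heart.
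\item A {\bf gate} between $k$-squares $S,S'$ with a common side is a path in $S\cup S'$ from the heart of the black square to the heart of the white one. It is firmly black up to one point and firmly white afterwards.
\item A {\bf black crossing} at $c$ is a black path in $\Lambda_k(c)$ joining the hearts of the two black $k$-squares at $c$. The set of configurations that have one is $Y_k(c)$. White crossings and $Y_k^*(c)$ are defined likewise.
\item A {\bf collar} of $c$ is a closed curve in $\Lambda_k(c)$ that winds once around $c$ at distance at least $3JL^{k-1}$. It consists of four consecutive arcs of diameter at least $JL^{k-1}$, one for each $k$-square at $c$ in cyclic order. Each arc is firmly of the colour of its square and meets its heart.
\end{itemize}
We call $c$ {\bf regular} if it has a collar and its four $k$-squares have cores.

For $k=0$, the heart and the core of a square are its centre, and a gate is the segment between two centres. A crossing at $c$ is a diagonal segment through $c$, so $Y_0(c)$ and $Y_0^*(c)$ say that $c$ is open and closed respectively. Every $0$-switch is regular.

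\begin{lemma}\label{dich}
Let $c$ be a regular $k$-switch, $k\ge1$. Consider configurations in which the collar and the four cores keep their colours.
\begin{itemize}
\item[(a)] Exactly one of $Y_k(c)$ and $Y_k^*(c)$ holds. Moreover, crossings of both colours cannot exist after any repainting that spares the cores.
\item[(b)] If a switch $y$ is pivotal for $Y_k(c)$ and its disc misses the collar and the cores, then $\cA(Q_0(y),3Q_{k-1}(y))$ holds.
\end{itemize}
\end{lemma}

\pf A black crossing meets the two black cores, and each core leaves $\Lambda_k(c)$. We therefore get a black path across $\Lambda_k(c)$ between two opposite quadrants. A white crossing would give a white path between the other two quadrants, and the two paths would have to meet.

The components in $\Lambda_k(c)$ of the four arcs of the collar form a closed walk of length four in a tree. Hence the two black arcs lie in one component, or the two white arcs do. This proves (a). It also shows that $Y_k(c)$ holds exactly when the black arcs are connected in $\Lambda_k(c)$.

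In (b), opening $y$ connects the black arcs and not the white ones, and closing $y$ does the reverse. So when the disc of $y$ is removed, the four arcs lie in four different components, all touching the disc. Each of them leaves $3Q_{k-1}(y)$.\epf

\subsection{Chains and Routes}

A {\bf black chain} is a sequence of $k$-switches in which consecutive terms are corners of a common black $k$-square. It {\bf works} if each of its switches has a firmly black crossing and each black $k$-square with a corner on it has a core. White chains are defined likewise.

A crossing starts in a heart and leaves the square, so it meets the core. The cores and crossings of a working chain therefore form a connected black set. This set contains a path that follows the chain, the piece belonging to a switch staying in the four $k$-squares at that switch. The same gluing applies to crossings in any $\omega_s$.

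Every nearest-neighbour path in $L^k\ZZ^2$ is both a black and a white chain. A {\bf route} is such a path, possibly closed, whose letter is constant and non-zero except at straight steps with letters $1,0,-1$ or $-1,0,1$ across a side of a $(k+1)$-square. At such a step, a black $k$-square at the switch with letter $1$ shares a side with a white $k$-square at the switch with letter $-1$. The route {\bf works} if its positive pieces work as black chains, its negative pieces work as white chains, and these pairs of squares have gates.

A working route is followed, within distance $L^k$, by a firmly coloured curve that changes colour once at each such step. Whether a chain or route works depends only on the switches within distance $L^k$ of it.

\section{Box Crossings and the Size of Clusters}\label{box}

We say that a curve of a given kind at level $k\ge1$ is {\bf reliable} if, for every $(k-1)$-cell $Q'$, such a curve exists outside $5Q'$ with probability at least $1-\varepsilon$. This event is independent of the switches in $5Q'$. At level $0$ we only ask that the curve exist with probability at least $1-\varepsilon$. Put $c_0=4^{-9J}$.

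\begin{lemma}\label{multi}
Let $k\ge0$. Suppose that $\PP_p(Y_j^*(c))\ge1/3$ for all neutral $j$-switches $c$ and all $j<k$. Then the following hold at level $k$.
\begin{itemize}
\item[(a)] Cores, gates and collars are reliable. So are firmly black crossings at switches with letter $1$, and firmly white crossings at switches with letter $-1$.
\item[(b)] $\PP_{1/2}(Y_k(c))\ge c_0$ if $\sigma_k(c)=-1$, and $\PP_p(Y_k^*(c))\ge c_0$ if $\sigma_k(c)=1$.
\item[(c)] If $c$ is neutral, then $\PP_{1/2}(Y_k(c))=\PP_{1/2}(Y_k^*(c))\in[\frac12-5\varepsilon,\frac12+5\varepsilon]$.
\end{itemize}
In particular, for $p=1/2$ these conclusions hold at every level.
\end{lemma}

\pf For $k=0$ use~(\ref{probs}). Assume the conclusions at level $k$, and the hypothesis for $j\le k$. A route of $n$ $k$-switches then works with probability at least $1-3n\varepsilon$. We measure lengths in units of $L^k$.

For each curve in (a) at level $k+1$ we list at least $J/7$ routes or chains, at mutual distance at least $4$. Any one of them produces the curve if it works.
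\begin{itemize}
\item For a core, take the square routes at depth $n$, where $2J<n<3J$ and $4\mid n$.
\item For a gate, take straight routes through the middle third of the common side, reaching depth $3J+1$ in both squares.
\item For a collar of $c$, take the routes $|z|=n$, where $3J+1<n<5J-1$ and $4\mid n$.
\item For a black crossing at $c$ with letter $1$, suppose by symmetry that $e(c)=1$. Take the diagonal black chains
\[
\{(i+t,-i+t):|t|\le4J\},\qquad |i|\le J/3,\quad 4\mid i .
\]
The middle switch of each is neutral. All the others have letter $1$, because the chain enters a black quadrant before it leaves the zone. White crossings at letter $-1$ are treated in the same way.
\end{itemize}
These attempts are independent, and each works with probability at least $1/4$. For the last item this uses (c), or the hypothesis in the white case. Given a $k$-cell $Q'$, at most four attempts come within distance $1$ of $5Q'$. All the others fail with probability at most $(3/4)^{J/7-4}\le\varepsilon$. This proves (a).

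For (b), let $\sigma_{k+1}(c)=-1$ and $e(c)=1$. The letters on the black chain $\{(t,t):|t|\le4J\}$ are $0$ or $1$. By the FKG inequality it works with probability at least $((1-\varepsilon)^2/3)^{8J+1}\ge c_0$. The other cases are symmetric.

In (c) the two probabilities are equal by Lemma~\ref{sym}(a). By (a), $c$ is regular with probability at least $1-5\varepsilon$. Now apply Lemma~\ref{dich}(a).\epf

For the rest of this section $p=1/2$.

\begin{theorem}\label{rsw}
For every $\lambda\ge1$ there is $c_\lambda>0$ with the following property. For $n\ge10$, every axis-parallel rectangle with sides $\lambda n$ and $n$ is crossed the long way by a black path with $\PP_{1/2}$-probability at least $c_\lambda$. The same holds for white paths.
\end{theorem}

\pf Choose $k$ with $10L^k\le n<10L^{k+1}$. A straight chain of at most $10\lambda L+5$ $k$-switches runs along the middle of the rectangle and past its ends. By Lemma~\ref{multi} and the FKG inequality, it works with probability at least $(c_0/2)^{10\lambda L+5}$.\epf

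A square $R$ has two exploration paths from its lower left to its upper right corner. For the first, the left and top sides are declared black and the other two white. For the second these boundary colours are exchanged. On the triangular lattice both converge to the same $SLE_6$~\cite{cn}.

\begin{theorem}\label{noconf}
For every sequence of meshes $\delta_n\to0$ there are a subsequence and a square $R$ such that, for percolation on $\delta_nG$ at $p=1/2$ and along the subsequence:
\begin{itemize}
\item[(a)] the horizontal and vertical open crossing probabilities of $R$ are both at least $9/10$;
\item[(b)] the two exploration paths in $R$ have no common subsequential limit in law.
\end{itemize}
Hence there is no homeomorphism $h$ of the plane such that these probabilities converge to Cardy's formula for $h(R)$, or such that the images of both paths under $h$ converge to $SLE_6$ in $h(R)$.
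\end{theorem}

\pf Choose $k_n$ with $\delta_nL^{k_n}\in[1,L)$, and pass to a subsequence along which this tends to some $\lambda$. Let $R=\lambda[2J,3J]^2$.

In units of $L^{k_n}$, consider the two rows $\{(i,j):J<i\le4J\}$ with $j=\lfloor13J/6\rfloor$ and $j=\lfloor17J/6\rfloor$, and the two corresponding columns. They lie in the frame of a black $(k_n+1)$-square, so all four work with probability at least $1-36J\varepsilon\ge9/10$. For large $n$ they give black horizontal crossings of the lower and upper thirds of $R$, and black vertical crossings of its left and right thirds. This proves (a).

On the same event, the first exploration path stays in the union of the lower and right thirds. The second stays in the union of the left and upper thirds. These conditions define disjoint closed sets of curves between the two corners, which gives (b).

Finally, the two values of Cardy's formula for a quadrilateral add up to $1$.\epf

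We turn to the size of clusters. For a square $B$ of side $n$, let $M(B)$ be the expected number of vertices of $B$ that are joined to distance $n$ by an open path. We compare it with two quantities, defined for $k\ge1$. The first is
\[
U_k=\sup_S\sum_{v\in S}\PP_{1/2}(v\text{ is joined to }\partial(3S)\text{ by a black path}),
\]
where $S$ ranges over $k$-squares and $v$ over vertices.

For the second, let $S$ be a black $k$-square and $S^\circ$ the set of its points of depth at least $2J$. A vertex is {\bf attached} in $S$ if it belongs to a connected black subset of $S^\circ$ that meets both the heart and $\partial S^\circ$. This is an increasing event, and such a subset meets every core of $S$. Let $V_k$ be the expected number of attached vertices. The zones do not meet $S^\circ$, so $V_k$ does not depend on $S$. It depends only on $(m_i,\rho_i)_{i<k}$.

\begin{lemma}\label{mass}
\begin{itemize}
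\item[(a)] $V_k\asymp U_k\asymp U_{k+1}$. If $k\ge2$ and $B$ has side $n\in[L^k,L^{k+1})$, then $M(B)\asymp V_k$.
\item[(b)] If $\rho_k=1$, then $V_{k+1}\ge L^2V_k/20$.
\item[(c)] If $\rho_k=-1$, then $U_{k+1}\le31LJ\,U_k$.
\end{itemize}
\end{lemma}

\pf (a) Clearly $U_{k+1}\le L^2U_k$. Also $V_{k+1}\le L^2U_k$, since the black set through an attached vertex has diameter at least $JL^k$.

Conversely, let $s$ be a $k$-square. By Lemma~\ref{sym}(b) there is a constant $k_1\ge2$ such that a copy of the pattern in $3s$ lies in the heart of a black $(k+k_1)$-square $S$. We may assume that $3s$ is this copy. By Theorem~\ref{rsw}, with probability at least $c$ there are a black circuit in $3s$ around $s$ and a black path from $s$ to $\partial S^\circ$. Every vertex of $s$ joined to $\partial(3s)$ is then attached. The FKG inequality gives $V_{k+k_1}\ge cU_k$. These three inequalities imply the first assertion.

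Covering $B$ by $(k-1)$-squares gives $M(B)\le CU_{k-1}$. On the other hand, $B$ contains a black $(k-1)$-square. With probability at least $c$ it has a core and its heart is joined by a black path to distance $3n$. So $M(B)\ge cV_{k-1}$ by the FKG inequality.

(b) A black $(k+1)$-square $S$ contains at least $L^2/10$ black $k$-squares $s$ at depth at least $L/4$. From a corner of $s$ a straight chain with letters $1$ leads to depth $2J-1$. It works with probability at least $1/2$. In that case every vertex attached in $s$ is attached in $S$. Apply the FKG inequality.

(c) Let $s$ be a $k$-square in a $(k+1)$-square $S$. If $v\in s$ is joined to $\partial(3S)$, then $v$ is joined to $\partial(3s)$, and $\partial(5s)$ is joined to $\partial(3S)$ outside $5s$. These two events are independent.

Suppose that $s$ has depth at least $6J+10$. If $S$ is white, a core of $S$ rules out the second event. If $S$ is black, the square route at distance $4L^k$ from $s$ has letters $-1$, and it rules out that event when it works. So the event has probability at most $L\varepsilon$. There are at most $30LJ$ other squares $s$, and the bound follows.\epf

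\section{Pivotal Switches and the Correlation Length}\label{piv}

Let again $p\in[1/2,3/5]$. Let $g_k(s)=\PP_s(Y_k(c))$ for a neutral $k$-switch $c$, and put
\[
\kappa=\kappa(p)=\inf\{k:g_k(p)>\tfrac12+L^{-3}\}.
\]
Then $\kappa(1/2)=\infty$, and by continuity $\kappa(p)\to\infty$ as $p\downarrow1/2$.

If Lemma~\ref{multi} applies at a level $k<\kappa$, then Lemma~\ref{dich}(a) gives $\PP_p(Y_k^*(c))\ge1-g_k(p)-5\varepsilon\ge1/3$. By induction, Lemma~\ref{multi} applies at all levels $k\le\kappa$. Below, $s$ is any number in $[1/2,p]$.

A $(k-1)$-cell in $Q_k(c)$ is {\bf central} if its centre is within $(J+10)L^{k-1}$ of $c$. A switch $x\in\ZZ^2$ in a central cell is a {\bf bridge} for $c$ if opening $x$ gives $Y_k(c)\setminus Y_k^*(c)$ and closing $x$ gives $Y_k^*(c)\setminus Y_k(c)$. A $0$-switch is its own bridge. Let $B_k(s)$ be the expected number of bridges of a neutral $k$-switch under $\PP_s$. Thus $B_0=1$, and $B_k$ depends only on $s$ and $(m_i,\rho_i)_{i<k}$.

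For a $j$-cell $K$ put $\hat K=K$ if $j=0$, and $\hat K=3K$ otherwise. For $j\le k$ define
\[
N_{j,k}(s)=\sup_Q\sum_{K\subset Q}\PP_s(\cA(\hat K,3Q)),\qquad F_k=N_{0,k},\qquad F_{-1}=1,
\]
where $Q$ ranges over $k$-cells and $K$ over $j$-cells. A bridge $x$ has four alternating arms to the four hearts, so $\cA(Q_0(x),3Q_{k-1}(x))$ holds. From this and independence,
\begin{equation}\label{easy}
B_k\le L^2F_{k-1},\qquad F_k\le F_jN_{j,k}\quad(1\le j\le k).
\end{equation}

The next lemma says that four arms can essentially only start near the centre of a neutral cell.

\begin{lemma}\label{local}
Let $1\le k\le\kappa$, let $c$ be a $k$-switch, and let $Q'$ be a $(k-1)$-cell in $Q=Q_k(c)$. There is an event of probability at least $1-L\varepsilon$, depending only on the switches outside $5Q'$, on which the following holds. Suppose that $K\subset3Q'$ is a square and $\omega_s\in\cA(K,3Q)$. Then $Q'$ is central and $c$ is neutral. Moreover, painting $K$ black produces a black crossing at $c$ and no white one, and painting it white does the reverse.
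\end{lemma}

\pf In $3Q\setminus K$ the two white arms separate the two black arms. Hence a closed curve around $K$ in this annulus, which must meet all four arms, changes colour at least four times.

Suppose that $Q'$ is not central. If its centre has depth at least $3J+3$ in a $k$-square, take the event that this square has a core outside $5Q'$. Otherwise consider the square of $(k-1)$-switches at distance $5L^{k-1}$ or $6L^{k-1}$ from its centre. It lies in the frames, avoids the zones, and meets at most one grid line of level $k$. We choose the distance so that none of its sides lies along that line. It is then a route with at most two changes of colour, and we take the event that it works. In both cases $\cA(K,3Q)$ is impossible.

Suppose that $Q'$ is central. Take the event that $c$ is regular and that, if $c$ is not neutral, it has outside $5Q'$ the firm crossing favoured by its letter. The collar and the cores automatically avoid $5Q'$. The two black arms first meet the collar in different black arcs, and the two white arms in different white arcs. Painting $K$ in either colour therefore produces a crossing of that colour. By Lemma~\ref{dich}(a) there is then none of the other colour. If $c$ were not neutral, its firm crossing would survive both repaintings, a contradiction.\epf

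Write $A_k=A(m_k)$.

\begin{lemma}\label{growth}
For $0\le j\le k\le\kappa$,
\begin{equation}\label{FN}
F_k\le2B_k,\qquad N_{j,k}\le L^2\prod_{i=j}^{k-1}2^{10}A_i,
\end{equation}
and
\begin{equation}\label{BB}
B_j\prod_{i=j}^{k-1}\frac{A_i}3\le B_k\le CB_j\prod_{i=j}^{k-1}2^{10}A_i .
\end{equation}
\end{lemma}

\pf Apply Lemma~\ref{local} with $K=Q_0(x)$. Its event is independent of $\cA(K,3Q')$. Summing over $x$ and $Q'$ gives
\begin{equation}\label{sep}
F_k\le B_k+L^3\varepsilon F_{k-1}\qquad(1\le k\le\kappa).
\end{equation}

Now let $k<\kappa$, and let $c$ be a neutral $(k+1)$-switch. We identify the $k$-switch $c+L^kz$ with $z$. For $|z|\le m_k$ let $\eta(z)$ be the indicator of $\omega_s\in Y_k(z)$. These variables depend on disjoint cells. There are at most $L^2$ of them, and their common mean is within $L^{-3}$ of $1/2$. So their joint law is within a factor $2$ of the uniform law.

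For a $(k-1)$-cell $Q'$, let $H(Q')$ be the event that all of the following curves exist outside $5Q'$:
\begin{itemize}
\item a core in each $k$-square meeting $\Lambda_{k+1}(c)$;
\item a collar at each $k$-switch in $\Lambda_{k+1}(c)$, and the favoured firm crossing at each one that is not neutral;
\item a collar and four cores for $c$.
\end{itemize}
By reliability it has probability at least $1-L^2\varepsilon$. On $H(Q')$, a switch with $\eta(z)=0$ has a white crossing. A chain that realizes $\eta\in\Psi_{m_k}$ (reflected if $e(c)=-1$) can be continued through the frames to the two hearts, and so gives a black crossing at $c$. In the same way a white chain that realizes $\eta\notin\Psi_{m_k}$ gives a white crossing.

\emph{Lower bound.} Suppose that $x\in Q'$ is a bridge for $z$, that $z$ is pivotal for $\Psi_{m_k}$ in $\eta$, and that $H(Q')$ holds. Then $x$ is a bridge for $c$. The first two events are independent. The first implies $\cA(Q_0(x),3Q')$, which is independent of $H(Q')$. There are $L^4$ cells $Q'$, so
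\begin{equation}\label{low}
B_{k+1}\ge\tfrac12A_kB_k-L^6\varepsilon F_{k-1}.
\end{equation}
For $k=0$ we have $x=z$, and the same argument applies with $Q'$ omitted, since none of the listed curves involves the switch $z$.

Starting from $F_0\le1=B_0$, induction with~(\ref{sep}) and~(\ref{low}) gives $B_{k+1}\ge A_kB_k/3$ and $F_{k+1}\le2B_{k+1}$.

\emph{Upper bound.} Let $j\le k-1$. Let $K\subset Q'\subset Q\subset Q^+$ be cells of levels $j$, $k-1$, $k$ and $k+1$, with $Q$ centred at $z$ and $Q^+$ at $c$. Consider the events of Lemma~\ref{local} for $(Q',Q)$ and for $(Q,Q^+)$, together with $H(Q')$ if $c$ is neutral. They are independent of $\cA(\hat K,3Q')$, and they all hold with probability at least $1-2L^2\varepsilon$.

Suppose that they hold and that $\cA(\hat K,3Q^+)$ occurs. Then $c$ and $z$ are neutral, $Q'$ is central in $Q$, and no crossing at $c$ avoids $\hat K$. We claim that $|z|\le m_k$ and that $z$ is pivotal in $\eta$. If not, there is a black or white chain as above that does not use $z$. The resulting crossing is made of cores and of crossings at other $k$-switches. It avoids $\hat K\subset 3Q'$, which is a contradiction.

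In particular, $z$ is pivotal for some choice of $\eta$ at its at most eight neighbours in the zone. This event is independent of $\cA(\hat K,3Q)$. Its probability is at most $2\cdot2^8$ times the probability that $z$ is pivotal under the uniform law. Summing over $K$,
\[
N_{j,k+1}\le2^9A_kN_{j,k}+2L^6\varepsilon N_{j,k-1}.
\]
As $N_{j,j}\le1$ and $N_{j,j+1}\le L^2$, the second bound in~(\ref{FN}) follows by induction. The upper bound in~(\ref{BB}) follows from~(\ref{easy}) and~(\ref{FN}).\epf

\begin{lemma}\label{window}
If $p>1/2$ is close enough to $1/2$, then $\kappa<\infty$ and
\[
(p-\tfrac12)B_\kappa(\tfrac12)\asymp1 .
\]
\end{lemma}

\pf All integrals are over $[1/2,p]$. Bridges are pivotal for $Y_k$, so Russo's formula gives $\int B_k\le C$. By~(\ref{BB}), $B_{k+1}\ge2B_k$ for $k<\kappa$. Hence $\kappa<\infty$ and
\begin{equation}\label{intup}
\int B_{\kappa-h}(s)\,ds\le C2^{-h}\qquad(0\le h\le\kappa).
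\end{equation}

Let $c$ be a neutral $\kappa$-switch. If $\omega_p\in Y_\kappa(c)$ and $\omega_{1/2}\notin Y_\kappa(c)$, some switch $y$ is pivotal at the time it opens. Its disc is not firmly coloured. If $c$ is regular, Lemma~\ref{dich}(b) therefore applies to $y$. The opening time has density at most $1$, so
\[
L^{-3}-5\varepsilon\le g_\kappa(p)-g_\kappa(\tfrac12)\le5\varepsilon+L^2\int F_{\kappa-1}(s)\,ds .
\]
By Lemma~\ref{growth}, $F_{\kappa-1}\le2B_{\kappa-1}$, and $B_{k+1}(s)\asymp B_k(s)$ for $k<\kappa$. Thus $\int B_{\kappa-h}\asymp1$ for each fixed $h$. It remains to find a constant $h$ such that, for $k=\kappa-h$,
\begin{equation}\label{stable}
B_k(s)\le2B_k(s')\qquad\text{for all }s,s'\in[1/2,p].
\end{equation}

Let $c$ be a neutral $k$-switch, $k\ge1$. For a central cell $Q'$, regularity of $c$ is independent of the switches in $3Q'$. So the expected number of bridges in $\omega_s$ on the event that $c$ is not regular is at most $5\varepsilon L^2F_{k-1}(s)\le B_k(s)/10$.

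When $c$ is regular, a switch $x$ in a central cell is a bridge exactly when it is pivotal for $Y_k(c)$. Suppose that it is pivotal in $\omega_s$ and not in $\omega_{s'}$. Then some $y\ne x$ opens at a time $u$ and changes its pivotality. In $\omega_u$, the switch $x$ is pivotal for some state of $y$, and $y$ is pivotal for some state of $x$. By Lemma~\ref{dich}(b), the following event $E(x,y)$ then holds in $\omega_u$:
\begin{itemize}
\item $\cA(Q_0(x),3Q_{k-1}(x))$ occurs for some state of $y$, and
\item $\cA(Q_0(y),3Q_{k-1}(y))$ occurs for some state of $x$.
\end{itemize}
This event does not depend on the states of $x$ and $y$. Hence
\begin{equation}\label{diff}
\tfrac9{10}B_k(s)\le B_k(s')+\int\sum_{x\ne y\in Q_k(c)}\PP_u(E(x,y))\,du .
\end{equation}

Consider the pairs with $10L^j<|x-y|\le10L^{j+1}$, where $0\le j\le k-1$. The squares $3Q_j(x)$ and $3Q_j(y)$ are disjoint and lie in $3Q_{j+2}(x)$. So $E(x,y)$ implies the three independent events
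\begin{gather*}
\cA(Q_0(x),3Q_j(x)),\qquad\cA(Q_0(y),3Q_j(y)),\\
\cA(3Q_{j+2}(x),3Q_{k-1}(x)),
\end{gather*}
the last being omitted if $j+2>k-1$. These pairs contribute at most $CF_j^2N_{j+2,k-1}$, where $N$ is read as $1$ in the omitted case. Pairs with $|x-y|\le10$ contribute at most $CN_{2,k-1}$. By Lemma~\ref{growth} and $A_i\ge10^5$, the sum in~(\ref{diff}) is at most
\[
C\sum_{j<k}B_j(u)^2\prod_{i=j}^{k-1}2^{10}A_i
\le CB_k(u)^2\sum_{j<k}\prod_{i=j}^{k-1}\frac{9\cdot2^{10}}{A_i}\le CB_k(u)^2 .
\]
Let $\bar B=\sup_sB_k(s)$. From~(\ref{diff}) and~(\ref{intup}) we get $\frac9{10}\bar B\le B_k(s')+C2^{-h}\bar B$. A large constant $h$ gives~(\ref{stable}). We have $\kappa>h$ when $p$ is close to $1/2$.\epf

\begin{theorem}\label{corr}
Let $p>1/2$ be close enough to $1/2$. Let $W(w,n)$ be the event that a white path joins the centre $w$ of a white unit square to distance $n$. There is $a(p)>0$ such that, for all $w$ and all $n\ge CL^\kappa$,
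\[
a(p)\exp(-Cn/L^\kappa)\le\PP_p(W(w,n))\le\exp(-cn/L^\kappa).
\]
\end{theorem}

\pf At level $\kappa-1$ every switch has a white crossing with $\PP_p$-probability at least $c_0$. Close all switches within distance $L^\kappa$ of $w$, and ask a straight white chain of $(\kappa-1)$-switches from there to distance $n$ to work. The FKG inequality gives the lower bound.

For the upper bound write $g_k=g_k(p)$ and $u=L^{-3}$. By Lemma~\ref{multi} for $p=1/2$ and monotonicity, black cores and black crossings at letter $1$ have $\PP_p$-probability at least $1-\varepsilon$ at \emph{all} levels. Continuing a chain through the frames, as in the proof of Lemma~\ref{growth}, gives
\[
g_{k+1}\ge\psi_{m_k}(g_k)-L^2\varepsilon\qquad(k\ge0).
\]
On $[\frac12,\frac12+u]$ we have $\psi'_{m_k}\ge A_k/2\ge2$. So at $g=\frac12+u$ the odds $\psi/(1-\psi)$ are at least $(1+2u)g/(1-g)$. By~(\ref{msineq}), the ratio of these two odds is non-decreasing in $g$. Hence, whenever $g_k\ge\frac12+u$,
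\[
1-g_{k+1}\le\frac{1-g_k}{1+u}+L^2\varepsilon .
\]
Since $g_\kappa>\frac12+u$, we obtain $1-g_k\le L^{-10}$ for all $k\ge\kappa+C$. The diagonal chain in the proof of Lemma~\ref{multi}(b) then deals with the letter $-1$ at the next level. So there is $k\le\kappa+C$ such that every $k$-switch has a black crossing with probability at least $1-L^{-9}$.

Call a $k$-cell good if the $16$ $k$-switches at distance $2L^k$ from its centre have black crossings and their black squares have cores. A cell is good with probability at least $1-L^{-8}$, and cells whose centres are at least $7L^k$ apart are independent. A good cell is surrounded by a black circuit. Thus, for $n\ge20L^k$, the event $W(w,n)$ gives a sequence of $N=\lceil n/(2L^k)\rceil$ distinct bad cells, starting at $w$, in which consecutive cells touch. This has probability at most $4\cdot8^NL^{-8N/169}\le e^{-N}$.\epf

\section{Prescribing the Exponents}\label{final}

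We can now prove the main result. Recall the constant $\gamma>0$ of~(\ref{gamma}).

\begin{theorem}\label{main}
Let $1<D<2$, $\nu>\dfrac1{\gamma(D-1)}$ and $\theta>0$. There is a self-dual, linearly repetitive planar lattice $G$ of bounded degree, obtained from the square lattice by altering at most a fraction $\theta$ of the edges, on which Bernoulli bond percolation has the following properties.
\begin{itemize}
\item[(a)] The critical point is $1/2$. At this point the box-crossing property holds for open and dual paths, uniformly in scale and position.
\item[(b)] At $p=1/2$, in every square of side $n\ge2$, the expected number of vertices joined to distance $n$ lies between $cn^D$ and $Cn^D$.
\item[(c)] For $p<1/2$ close to $1/2$ and every vertex $v$, all limit points of
\[
-\frac1n\log\PP_p(v\text{ is joined to distance }n)\qquad(n\to\infty)
\]
lie between $c(\frac12-p)^\nu$ and $C(\frac12-p)^\nu$.
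\item[(d)] Cardy's formula and convergence to $SLE_6$ fail along every sequence of meshes and after every homeomorphism of the plane, in the sense of Theorem~\ref{noconf}.
\end{itemize}
\end{theorem}

\pf Choose $\mu$ with $1/(\gamma\nu)<\mu<D-1$, and $0<\mu'<\min(\mu,1/(2\nu))$. Since $A(m)\le(2m+1)^2$, for large $L$ we have
\begin{gather*}
31LJ\le L^D\le L^2/20,\qquad 26J/L\le\theta,\\
2^{10}A(J')\le L^{1/\nu}\le A(J)/3 .
\end{gather*}
Put $a_k=L^{-Dk}V_k$ and $b_k=L^{-k/\nu}B_k(1/2)$. Both depend only on $(m_i,\rho_i)_{i<k}$. We may therefore define the sequences recursively, keeping $\rho_0=0$:
\[
\rho_k=\begin{cases}1&\text{if }a_k\le1,\\-1&\text{if }a_k>1,\end{cases}
\qquad\qquad
m_k=\begin{cases}J&\text{if }b_k\le1,\\J'&\text{if }b_k>1.\end{cases}
\]

By Lemma~\ref{mass}(a), $a_{k+1}\asymp a_k$. By Lemma~\ref{mass}(b), $a_{k+1}\ge a_k$ when $a_k\le1$. If $a_j,\dots,a_{k-1}>1$, then Lemma~\ref{mass}(c) gives $U_k\le L^{D(k-j)}U_j$, and so $a_k\le Ca_j$. The same three statements hold for $(b_k)$, by~(\ref{BB}) at $p=1/2$. Lemma~\ref{seq} now gives
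\[
V_k\asymp L^{Dk},\qquad B_k(1/2)\asymp L^{k/\nu}.
\]

Part (b) follows from Lemma~\ref{mass}(a); bounded $n$ only affects the constants. By Lemma~\ref{window}, $L^{\kappa(p)}\asymp(p-\frac12)^{-\nu}$. Theorem~\ref{corr} and self-duality then give (c). Part (d) is Theorem~\ref{noconf}, and the geometric properties of $G$ are in Lemma~\ref{sym}.

Box-crossing is Theorem~\ref{rsw}. It implies that at $p=1/2$ infinitely many white circuits surround the origin, so there is no infinite open cluster. For $p$ slightly above $1/2$, Theorem~\ref{corr} and the Borel--Cantelli lemma show that the white circuits around the origin are almost surely bounded in size, so there is an infinite open cluster. This proves (a).\epf

\begin{remark}
The range of $D$ cannot be enlarged. Box-crossing for dual paths bounds the expectation in (b) by $Cn^{2-c}$. Box-crossing for both colours, with the tortuosity bound of~\cite{ab}, bounds it below by $cn^{1+c}$.
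\end{remark}

\begin{remark}
The number $\gamma$ is $2$ minus the (upper) four-arm exponent of the square lattice~\cite{kesten}. Given Cardy's formula on that lattice~\cite{square}, the arguments of~\cite{cn,sw} yield $\gamma=3/4$. Our proofs do not use this value. With it, Theorem~\ref{main} produces every $\nu>4/3$. It also produces lattices with the triangular-lattice dimension $D=91/48$ and any $\nu>64/43$.
\end{remark}

\appendix
\section{Sequences with Feedback}

\begin{lemma}\label{seq}
Let $(a_k)_{k\ge1}$ be positive and let $C\ge1$. Suppose that
\begin{itemize}
\item $C^{-1}\le a_{k+1}/a_k\le C$ for all $k$;
\item $a_{k+1}\ge a_k$ whenever $a_k\le1$;
\item $a_k\le Ca_j$ whenever $j<k$ and $a_j,\dots,a_{k-1}>1$.
\end{itemize}
Then $\min(a_1,C^{-1})\le a_k\le C\max(a_1,C)$ for all $k$.
\end{lemma}

\pf The first two conditions give $a_{k+1}\ge\min(a_k,C^{-1})$, and hence the lower bound. If $a_k>1$, let $j\le k$ be the least index with $a_j,\dots,a_k>1$. Then $j=1$ or $a_j\le Ca_{j-1}\le C$. In both cases $a_k\le Ca_j$ gives the upper bound.\epf

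\begin{thebibliography}{99}

\bibitem{ab} M.~Aizenman and A.~Burchard, H\"older regularity and dimension bounds for random curves, \emph{Duke Math. J.} {\bf 99} (1999).

\bibitem{ah} O.~Angel and T.~Hutchcroft, Counterexamples for percolation on unimodular random graphs, \emph{Contemp. Math.} {\bf 719} (2018).

\bibitem{beffara} V.~Beffara, Is critical 2D percolation universal?, in \emph{In and Out of Equilibrium 2}, Birkh\"auser (2008).

\bibitem{bo} A.~N.~Berker and S.~Ostlund, Renormalisation-group calculations of finite systems: order parameter and specific heat for epitaxial ordering, \emph{J. Phys. C} {\bf 12} (1979).

\bibitem{cn} F.~Camia and C.~M.~Newman, Critical percolation exploration path and $SLE_6$: a proof of convergence, \emph{Probab. Theory Related Fields} {\bf 139} (2007).

\bibitem{cardy} J.~L.~Cardy, Critical percolation in finite geometries, \emph{J. Phys. A} {\bf 25} (1992).

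\bibitem{gm} G.~R.~Grimmett and I.~Manolescu, Bond percolation on isoradial graphs: criticality and universality, \emph{Probab. Theory Related Fields} {\bf 159} (2014).

\bibitem{hm} U.~T.~Hansen and I.~Manolescu, Universality of large-scale geometry for critical random-cluster models, arXiv:2611.00425 (2026).

\bibitem{harris} A.~B.~Harris, Effect of random defects on the critical behaviour of Ising models, \emph{J. Phys. C} {\bf 7} (1974).

\bibitem{kesten} H.~Kesten, Scaling relations for 2D-percolation, \emph{Comm. Math. Phys.} {\bf 109} (1987).

\bibitem{lp} J.~C.~Lagarias and P.~A.~B.~Pleasants, Repetitive Delone sets and quasicrystals, \emph{Ergodic Theory Dynam. Systems} {\bf 23} (2003).

\bibitem{lpsa} R.~Langlands, P.~Pouliot and Y.~Saint-Aubin, Conformal invariance in two-dimensional percolation, \emph{Bull. Amer. Math. Soc.} {\bf 30} (1994).

\bibitem{lsw} G.~F.~Lawler, O.~Schramm and W.~Werner, One-arm exponent for critical 2D percolation, \emph{Electron. J. Probab.} {\bf 7} (2002).

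\bibitem{luck} J.~M.~Luck, A classification of critical phenomena on quasi-crystals and other aperiodic structures, \emph{Europhys. Lett.} {\bf 24} (1993).

\bibitem{ms} E.~F.~Moore and C.~E.~Shannon, Reliable circuits using less reliable relays, \emph{J. Franklin Inst.} {\bf 262} (1956).

\bibitem{voronoi} OpenAI, Cardy's formula for critical Poisson--Voronoi percolation, preprint, github.com/openai/math (2026).

\bibitem{square} OpenAI, preprint on critical square-lattice bond percolation (2026), Theorem~1.2, as quoted in Section~1.2 of~\cite{voronoi}.

\bibitem{rks} P.~J.~Reynolds, W.~Klein and H.~E.~Stanley, A real-space renormalization group for site and bond percolation, \emph{J. Phys. C} {\bf 10} (1977).

\bibitem{schramm} O.~Schramm, Scaling limits of loop-erased random walks and uniform spanning trees, \emph{Israel J. Math.} {\bf 118} (2000).

\bibitem{smirnov} S.~Smirnov, Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits, \emph{C. R. Acad. Sci. Paris} {\bf 333} (2001).

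\bibitem{sw} S.~Smirnov and W.~Werner, Critical exponents for two-dimensional percolation, \emph{Math. Res. Lett.} {\bf 8} (2001).

\bibitem{wh} A.~Weinrib and B.~I.~Halperin, Critical phenomena in systems with long-range-correlated quenched disorder, \emph{Phys. Rev. B} {\bf 27} (1983).

\end{thebibliography}

\end{document}
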